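# Tight Bounds for the Stackelberg Minimum Spanning Tree Game in Subexponential Time and for Its Matroid Generalization

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the *Stackelberg Minimum Spanning Tree* game (StackMST), a leader prices the blue edges of an $n$-vertex graph whose red edges have fixed costs. She earns the prices of the blue edges that appear in a minimum spanning tree. We determine, up to a constant factor, how well this game can be approximated in subexponential time. For every $\delta>0$ we give an $O(1/\delta)$-approximation algorithm running in time $2^{O(n^\delta)}$, which also works when blue edges have activation costs and the leader has a budget. Under the Exponential Time Hypothesis, every algorithm with this running time has ratio $\Omega(1/\delta)$, even without a budget. We then show that no such algorithm should be expected when spanning trees are replaced by bases of a matroid. On transversal matroids, the ratio $\min\{k,1+\ln n,1+\ln\rho\}$ of the single-price algorithm is optimal in each of its three terms, including the leading constant, unless $\mathsf P=\mathsf{NP}$. Here $k$ is the number of distinct positive red costs and $\rho$ is their largest ratio.

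## 1 Introduction

In a Stackelberg game [18], a *leader* commits to a decision and a *follower* reacts optimally. In network pricing games [7, 15], the leader sets the prices of the links she owns, and the follower buys a cheapest subnetwork of a prescribed kind. A simple strategy is always available to her: put one price on all her links, and try every reasonable value. This *single-price algorithm* is within a logarithmic factor of the optimum [2, 7, 8]. A basic question in the area is how much computation it takes to do better.

An instance of StackMST is a graph on $n$ vertices, possibly with parallel edges. It consists of a spanning tree $T$ of *red* edges with non-negative costs and a set $B$ of *blue* edges. The leader prices the blue edges. The follower buys a minimum spanning tree (MST), breaking ties in her favor, and she collects the prices of its blue edges. In the *budgeted* game StackMST$(\gamma,\Delta)$ of Bilò, Gualà, Leucci and Proietti [3], each blue edge $e$ also has an activation cost $\gamma(e)\ge0$, and the edges she offers must have total activation cost at most $\Delta$. In the *matroid* game, the red and blue objects are the $n$ elements of a matroid spanned by the red ones, and the follower buys a basis of minimum weight.

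Logarithms are binary unless written $\ln$. Running times omit factors polynomial in the input length. The Exponential Time Hypothesis (ETH) [14] implies that 3SAT on $\nu$ variables cannot be solved in time $2^{o(\nu)}$.

*Previous work.* Cardinal et al. [8] proved that StackMST is APX-hard. They showed that the single-price algorithm has ratio $\min\{k,1+\ln|B|,1+\ln\rho\}$, where $k$ is the number of distinct positive red costs and $\rho$ is the largest ratio between them. They also observed that this analysis holds for all matroids. The game is NP-hard on planar graphs and polynomial for bounded treewidth [9].

Bilò et al. [3] extended the single-price guarantee to the budgeted game, and obtained constant ratios for complete graphs and for red trees of bounded radius. They asked whether StackMST has a constant-factor approximation, as had been asked in [8], and whether the budget makes approximation harder. To our knowledge, the bounds of [8] are the best published ones for general graphs.

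For shortest paths, a logarithmic approximation [17] and hardness within $2-\epsilon$ [6] are known. Böhnlein and Schaudt [5] study pricing for special classes of matroids. Böhnlein, Kratsch and Schaudt [4] extend the single-price guarantee to a general continuous model, and show that it is hard to decide whether that guarantee can be exceeded. Grüne et al. [13] treat followers who solve NP-hard problems.

*Our results.* We prove the following.

1. For every $\delta>0$, StackMST$(\gamma,\Delta)$ can be approximated within $O(1/\delta)$ in time $2^{O(n^\delta)}$. The same algorithm achieves ratio $O(\log n/\log\log n)$ in time $n^{O(\log\log n)}$.
2. Under ETH, every algorithm for StackMST running in time $2^{O(n^\delta)}$ has ratio $\Omega(1/\delta)$.
3. For every $\epsilon>0$, the game on transversal matroids is NP-hard to approximate within $(1-\epsilon)\ln n$. It is also NP-hard within $k-\epsilon$ for each fixed $k\ge2$, and within $(1-\epsilon)(1+\ln\rho)$ for each fixed $\rho>1$.

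The constants hidden in the ratios of (1) and (2) are absolute. These two results give a quantitative answer to the constant-factor question: under ETH, a large constant ratio $r$ takes time $\exp(n^{\Theta(1/r)})$, with or without a budget. In particular, every constant ratio is NP-hard, but under ETH no polynomial-time reduction can establish a gap that tends to infinity. The situation recalls the subexponential algorithm for Unique Games [1], although the methods are unrelated. Result (3) settles the approximability of the matroid game and shows that (1) depends on the structure of graphs.

Sections 2, 3 and 4 prove these results in order, and Section 5 lists open problems.

## 2 StackMST$(\gamma,\Delta)$ can be approximated within $O(1/\delta)$ in time $2^{O(n^\delta)}$

The single-price algorithm collects the revenue of one out of $O(\log n)$ price levels. Our algorithm collects a constant fraction of the revenue of $L$ consecutive levels. We show that this revenue, apart from a portion that is easy to obtain, comes from disjoint pieces of size $2^{O(L)}$. We solve every possible piece by exhaustive search and combine the pieces by rounding a linear program. Exhaustive search on small pieces was used for a different pricing problem by Gamzu and Segev [12].

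### 2.1 Sales, clusters and groups

A *sale* is a set $F\subseteq B$ with positive prices such that every cycle of $T\cup F$ contains a red edge at least as expensive as each of its blue edges. Its *revenue* is the sum of the prices.

If the leader offers exactly a sale, Kruskal's algorithm with ties broken for blue buys all of it. Conversely, the blue edges of positive price in an MST form a sale. Indeed, let $e$ be the most expensive blue edge of a cycle. The cycle crosses the cut that $e$ defines in the MST a second time, on a red edge that cannot be cheaper than $e$. So the leader seeks a sale of maximum revenue within her budget; this restates [8, Lemma 2]. Deleting edges or lowering prices turns a sale into a sale.

Fix numbers $c_1>\dots>c_D>0$, and let $F$ be a set of blue edges with prices among them. An edge of price $c_d$ has *level* $d$. Larger levels are *deeper* and smaller ones *shallower*.

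- The *level-$d$ clusters* are the components formed by the red edges of cost less than $c_d$.
- The *level-$d$ groups* are the components formed by these red edges together with the edges of $F$ deeper than $d$.

Clusters and groups carry their level, and those of level $d$ have *weight* $c_d$. A group is a union of clusters of its level. Every level-$d$ group, and every level-$d$ edge, lies inside one group of each shallower level.

**Lemma 1.** *$F$ is a sale if and only if, for every $d$, its level-$d$ edges form a forest after the level-$d$ groups are contracted.*

*Proof.* Consider a cycle that violates the definition of a sale, and let $d$ be the level of its most expensive blue edge. The cycle consists of level-$d$ edges and of edges that define the level-$d$ groups. Such a cycle exists exactly when the level-$d$ edges contain a cycle, possibly a loop, after the contraction. ∎

By rooting the trees of these forests, we can *charge* each edge of a sale to a group of its level that contains exactly one of its endpoints, so that no group is charged twice. The revenue is then the total weight of the charged groups.

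### 2.2 Removing the budget

Discard all edges with $\gamma(e)>\Delta$, and assume that the optimal revenue $r^*$ is positive. Let $c_1$ be the highest price at which a single blue edge is a sale. Then $c_1\le r^*<nc_1$. Set $D=\lceil\log n\rceil+3$ and $c_d=2^{1-d}c_1$. By trying $O(\log n)$ values, we may assume that we know a number $\lambda$ with $\lambda\le r^*<2\lambda$.

An edge $e$ is *affordable at level $d$* if $\gamma(e)\lambda\le8\Delta c_d$. It is then affordable at all shallower levels. A sale is *affordable* if its prices are among the $c_d$ and each edge is affordable at its own level. An affordable sale need not respect the budget.

**Lemma 2.** *There is an affordable sale of revenue at least $r^*/4$. Every affordable sale of revenue $r$ contains an efficiently computable sale that respects the budget and has revenue at least $\min\{r,r^*/32\}$.*

*Proof.* In an optimal sale, the edges cheaper than $c_D$ earn at most $nc_D\le r^*/4$. Delete them and round the other prices down to the values $c_d$. This leaves revenue at least $3r^*/8$. An edge that is not affordable has price less than $\gamma(e)\lambda/(8\Delta)$, so such edges earn at most $\lambda/8\le r^*/8$ in total. Delete them too.

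For the second claim, any part of an affordable sale with revenue at most $\lambda/8$ respects the budget. If some edge has price at least $\lambda/16$, keep only that edge. Otherwise add edges until their revenue reaches $\lambda/16$ or none is left. ∎

It remains to approximate the best affordable sale.

### 2.3 The algorithm

A level-$d$ cluster is *active* if some blue edge affordable at level $d$ has exactly one endpoint in it. Let $A$ be the maximum total weight of a family of pairwise disjoint active clusters, of any levels. A maximum family can be found by dynamic programming on the hierarchy of clusters. Note that level $d$ has at most $A/c_d$ active clusters.

The next lemma is close in spirit to the decomposition into stars in [3].

**Lemma 3.** *An affordable sale of revenue at least $A/3$ can be found in polynomial time.*

*Proof.* For each cluster $C$ of a maximum family, choose an edge witnessing that $C$ is active. Draw an arc from $C$ to the member of the family containing the other endpoint of that edge, if there is one. All out-degrees are at most 1, so the underlying graph is 2-degenerate and we can 3-color it.

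Keep the heaviest color class, and price the edge of each kept cluster at the weight of that cluster. A kept cluster of level $d$ is touched by no kept edge but its own. Every cycle through that edge must therefore cross the boundary of the cluster again on a red edge, which costs at least $c_d$. ∎

Fix an integer $L\ge1$ and split the levels into $\lceil D/L\rceil$ *bands* of at most $L$ consecutive levels. Consider one band, with deepest level $j$. A cluster of the band is *light* if it contains at most $2^{L+1}$ active clusters of the band, and *heavy* otherwise. Here a cluster is considered to contain only clusters of its own or deeper levels.

The band has at most $2A/c_j$ active clusters. Hence each of its levels has at most $A/(2^Lc_j)$ heavy clusters. The weights $c_d$ in the band sum to at most $2^Lc_j$, so

$$\text{the heavy clusters of the band have total weight at most }A.\tag{1}$$

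A *piece* $S$ consists of a level $d$ of the band and a union of at most $L$ light level-$d$ clusters. Its *value* $\operatorname{val}(S)$ is the maximum revenue of an affordable sale that lies inside $S$ and uses only levels of the band deeper than $d$.

There are $n^{O(L)}$ pieces, and each value can be computed in time $2^{O(8^L)}$. Indeed, a level-$i$ edge of an affordable sale joins two distinct active level-$i$ clusters. By Lemma 1, only this pair of clusters matters, and no pair is used twice. A piece has at most $(L2^{L+1})^2=O(8^L)$ such pairs, and we try all sets of pairs.

Let $\mathrm{LP}$ be the optimum of

$$\max\sum_S\operatorname{val}(S)\,x_S\qquad\text{subject to}\qquad x\ge0,\qquad\sum_{S\ni v}x_S\le1\ \text{ for every vertex }v.$$

**Lemma 4.** *In any affordable sale, the edges whose level is in the band earn at most $3A+\mathrm{LP}$.*

*Proof.* We bound the weight of the charged groups of the band.

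Suppose a level-$d$ group has at least two clusters. Each of them is left by a deeper edge of the sale, and is therefore active. So level $d$ has at most $A/(Lc_d)$ groups with more than $L$ clusters. Over the band, these groups weigh at most $A$. By (1), the groups in which one of the clusters is heavy also weigh at most $A$.

The remaining charged groups are pieces. Call one *maximal* if it is not contained in another of shallower level. The maximal pieces are pairwise disjoint. Each contains an active cluster of its own level, namely the one left by the edge charged to it. So they weigh at most $A$.

Every other remaining group is contained in a maximal piece $S$ of shallower level, and the edge charged to it lies inside $S$. These edges earn at most $\operatorname{val}(S)$ in each $S$. The maximal pieces give an integral solution of the linear program, so the total is at most $\mathrm{LP}$. ∎

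The rounding follows the familiar scheme of sampling and then resolving conflicts [10]. It loses only a constant factor because we resolve conflicts edge by edge, without discarding whole pieces.

**Lemma 5.** *Given the optimal sales of the pieces, an affordable sale of revenue at least $\mathrm{LP}/8$ can be found in time $n^{O(L)}$.*

*Proof.* Solve the linear program, and order the pieces from shallow to deep. Sample each piece $S$ independently with probability $x_S/4$. For a sampled piece $S$, let $X_S$ be the set of its vertices that belong to no earlier sampled piece. Keep those edges of the optimal sale of $S$ that have both endpoints in $X_S$.

Given that $S$ is sampled, each endpoint of an edge is lost with probability at most $1/4$. The expected revenue is thus at least $\mathrm{LP}/8$. This expectation is an explicit sum of products, so the method of conditional expectations derandomizes the sampling.

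It remains to check that the kept edges form a sale. The sets $X_S$ are disjoint. If $S$ has level $d$, then $X_S$ is a union of level-$d$ clusters, because earlier pieces are not deeper. Suppose some cycle violates the definition, and let its most expensive blue edge lie in $X_S$. Its red edges cost less than $c_d$, so they do not leave $X_S$. No kept blue edge leaves $X_S$ either. The cycle then violates the definition for the sale of $S$, a contradiction. ∎

The algorithm takes the best of the sales given by Lemma 3 and, for every band, by Lemma 5. If its revenue is $r$, Lemmas 2 and 4 give $r^*/4\le17\lceil D/L\rceil\,r$. Restoring the budget with Lemma 2, we obtain:

**Theorem 1.** *For every integer $L\ge1$, StackMST$(\gamma,\Delta)$ can be approximated within $68\lceil D/L\rceil=O(1+\frac{\log n}{L})$ in deterministic time $n^{O(L)}2^{O(8^L)}$.*

Result (1) follows by taking $L=\lceil\frac\delta4\log n\rceil$ or $L=\lceil\frac13\log\log n\rceil$. A constant $L$ gives ratio $\epsilon\log n+O(1)$ in polynomial time, for any fixed $\epsilon>0$.

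## 3 The ratio $O(1/\delta)$ is optimal under ETH

We compose $K$ copies of a set packing instance. This raises the size to the power $K$ and creates a gap of $\Omega(K)$. If the instance has an exact cover, the products of its sets form groups that earn the same amount in each of $K$ stages. Otherwise, each time the leader forms small groups, she permanently loses a constant fraction of what they can earn. Her revenue is then bounded by a geometric series.

### 3.1 A packing problem with small intersections

We start from the following theorem on bounded three-dimensional matching.

**Theorem (Petrank [16]).** *There are constants $\epsilon_0>0$ and $b\ge2$ and a polynomial-time reduction with the following properties. It maps a 3SAT formula $\varphi$ to a family $\mathcal H_0$ of 3-element subsets of a set $V_0$, with every element in at most $b$ members. If $\varphi$ is satisfiable, some subfamily partitions $V_0$. Otherwise, pairwise disjoint members cover at most $(1-\epsilon_0)|V_0|$ elements.*

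For a family $\mathcal H$ of $t$-element subsets of $V$, define

$$q(\mathcal H)=\max\frac{\sum_i|A_i|^2}{t|V|}.$$

The maximum is over all collections of pairwise disjoint sets $A_i$, each contained in a member of $\mathcal H$. In $\mathcal H_0$, an element of a set $A_i$ with $|A_i|\le2$ contributes at most $2/(3|V_0|)$. So if $\varphi$ is unsatisfiable, then $q(\mathcal H_0)\le\theta$, where $\theta=1-\epsilon_0/3$.

**Lemma 6.** *For every integer $M\ge2$ we can construct a family $\mathcal H$ of subsets of size $t=3M^{b-1}$ of a set $V$ of size $M^b|V_0|$, such that:*

1. *every element lies in at most $b$ members;*
2. *two distinct members share at most $t/M$ elements;*
3. *if a subfamily of $\mathcal H_0$ partitions $V_0$, then a subfamily of $\mathcal H$ partitions $V$;*
4. *$q(\mathcal H)\le q(\mathcal H_0)$.*

*Proof.* Let $V=V_0\times[M]^b$. For each $v\in V_0$, assign distinct coordinates of $[M]^b$ to the members containing $v$. For $f\in\mathcal H_0$ and $i\in[M]$, let the member $(f,i)$ consist of all $(v,y)$ such that $v\in f$ and the coordinate of $y$ assigned to $f$ equals $i$. The first three properties are immediate.

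For the fourth, merging sets contained in the same member cannot decrease the objective. So consider disjoint sets $A_{f,i}\subseteq(f,i)$. Choose independent uniform indices $\iota(f)\in[M]$. For each $v$, let $y(v)$ have $\iota(f)$ in the coordinate assigned to $f$, and independent uniform values in the unassigned coordinates. The sets

$$A_f=\{v\in f:(v,y(v))\in A_{f,\iota(f)}\}$$

are pairwise disjoint, and $\mathbb E[\,|A_f|\mid\iota(f)=i\,]=|A_{f,i}|/M^{b-1}$. By Jensen's inequality,

$$q(\mathcal H_0)\ge\frac{\sum_f\mathbb E|A_f|^2}{3|V_0|}\ge\frac{\sum_{f,i}|A_{f,i}|^2}{3|V_0|M^{2b-1}}=\frac{\sum_{f,i}|A_{f,i}|^2}{t|V|}.\qquad∎$$

### 3.2 Nested partitions

Fix an integer $K\ge1$. Put $\eta=1/(Kb^K)$ and $M=2K/\eta^3$, and take $(V,\mathcal H)$ from Lemma 6.

For $j\le K$, a *$j$-box* is a product of $j$ members of $\mathcal H$. It is a subset of $V^j$ with $t^j$ points, which we number arbitrarily. A *$j$-type* is a pair $(p,p')\in[t^j]^2$. A set $P\subseteq V^j$ *contains* this type if it contains the $p$-th and the $p'$-th point of some $j$-box. Let $\operatorname{cov}(P)$ be the fraction of $j$-types that $P$ contains.

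We identify a subset of $V^j$ with the set of its extensions in $V^K$, and write $\mu$ for the uniform measure on $V^K$. A $j$-box has measure $\tau_j=(t/|V|)^j$. Summing over all $j$-boxes $Q$,

$$\tau_j\operatorname{cov}(P)\le\sum_Q\mu(Q\cap P)^2/\tau_j.\tag{2}$$

**Lemma 7.** *Suppose $q(\mathcal H)\le\theta$. For $j=1,\dots,K$, let $\Pi_j$ be a partition of $V^j$, with $\Pi_{j+1}$ refining $\Pi_j$. Then*

$$\sum_{j=1}^K\tau_j\sum_{P\in\Pi_j}\operatorname{cov}(P)\le2+\frac4{1-\theta}.$$

*Proof.* Since $\operatorname{cov}(P)\le1$, the parts with $\mu(P)>K\tau_j$ contribute at most $1/K$ for each $j$. To the other parts we apply (2). Every point lies in at most $b^j$ of the $j$-boxes. So the terms with $\mu(Q\cap P)<\eta\tau_j$ sum to at most $\eta b^j\le1/K$ for each $j$. These two contributions total at most 2.

Call the triple $(j,Q,P)$ of a remaining term a *fragment*. A part $P$ with $\mu(P)\le K\tau_j$ satisfies $\sum_Q\mu(Q\cap P)\le\tau_j/\eta$, so it has at most $1/\eta^2$ fragments.

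*Making the fragments laminar.* The *core* of a fragment $(j,Q,P)$ is obtained from $Q\cap P$ by removing the box $Q'$ of every fragment $(j',Q',P')$ with

$$j'\le j,\qquad P'\supseteq P,\qquad Q'\not\supseteq Q.$$

There are at most $K/\eta^2$ such boxes. Each differs from $Q$ in some factor, so it meets $Q$ in measure at most $\tau_j/M$. In total we remove at most $\eta\tau_j/2$, and the core keeps at least half of $Q\cap P$. Give a fragment with box $Q$ and core $Y$ the weight $w=\mu(Y)^2/\mu(Q)$. It suffices to show that the weights sum to at most $1/(1-\theta)$.

Suppose that the cores of $(j',Q',P')$ and $(j,Q,P)$ meet, where $j'\le j$. Then $P\subseteq P'$. Moreover $Q\subseteq Q'$, since otherwise $Q'$ would have been removed. Thus $Q$ and $Q'$ have the same first $j'$ factors, and every box removed from the first fragment is also removed from the second. So the second core is contained in the first, and the two fragments coincide if $j=j'$.

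The fragments therefore form a forest in which siblings have disjoint cores. Add a root with $j=0$, box and core $V^K$, and weight 1.

*Each generation loses a factor $\theta$.* Consider a node with index $j<K$, box $Q$ and core $Y$. Write the points of $V^K$ as $(u,a,z)$, with $u\in V^j$ and $a\in V$. The box of a child has the form $Q'=Q\times f\times Z$, where $f\in\mathcal H$ and $Z\subseteq V^{K-j-1}$. Let $Y'$ be its core, and put

$$s(u,z)=|\{a:(u,a,z)\in Y'\}|.$$

For uniform $(u,z)$ we have $\mu(Y')=\mathbb E[s]/|V|$. Write $\mu(Z)$ for the density of $Z$. The function $s$ vanishes outside an event of probability $\mu(Y)\mu(Z)$, and $\mu(Q')=\mu(Q)\mu(Z)\,t/|V|$. By Cauchy–Schwarz, the weight of the child satisfies

$$\frac{\mu(Y')^2}{\mu(Q')}\le\frac{\mu(Y)}{\mu(Q)}\cdot\frac{\mathbb E[s^2]}{t|V|}.$$

For fixed $(u,z)$, the sets counted by $s$ for the different children are disjoint subsets of members of $\mathcal H$. They are all empty unless $u\in Y$. Hence the values $\mathbb E[s^2]/(t|V|)$ sum over the children to at most $\theta\mu(Y)$. The children thus weigh at most $\theta$ times their parent, and the claim follows. ∎

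### 3.3 The reduction

The vertices are strings made of $K$ *stages*. Stage $j$ consists of one coordinate with values in $V$, followed by $Kt^j$ coordinates called *steps*. The value of a step of stage $j$ is a $j$-type together with a bit.

Number all the steps $1,\dots,D$ from left to right. A *$d$-prefix* is a prefix ending with step $d$. If step $d$ is in stage $j$, we write it as $(u,x)$, where $u\in V^j$ and $x$ lists the $d$ step values. Let $n_d$ be the number of $d$-prefixes, and put $c_d=1/n_d$. Fix a default value for every coordinate. The *representative* of a prefix is its extension by default values.

*Red edges.* Join the representative of each $d$-prefix to that of its $(d-1)$-prefix, when they differ, by an edge of cost $c_d$. The 0-prefix is the empty string. This gives a spanning tree whose level-$d$ clusters correspond to the $d$-prefixes.

*Blue edges.* Take a step $d$ of stage $j$, a list $x'$ of values for the earlier steps, a $j$-type $\sigma=(p,p')$, and a $j$-box with $p$-th point $u$ and $p'$-th point $u'$. For every such choice, join the representatives of

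$$(u,\;x',(\sigma,0))\qquad\text{and}\qquad(u',\;x',(\sigma,1)).$$

We call $d$ the *home* of this edge.

For fixed $K$, the graph has $n=O(|V_0|^K)$ vertices and is built in polynomial time.

**Lemma 8.** *If $\varphi$ is satisfiable, there is a sale of revenue $K^2/2$.*

*Proof.* Take a subfamily of $\mathcal H$ that partitions $V$, and call a box *good* if all its factors belong to it. Offer every edge defined by a good box at price $c_d$, where $d$ is its home.

Fix a step $d$ of stage $j$. The sets $Q\times\{x\}$, with $Q$ a good $j$-box, partition the $d$-prefixes. Every deeper edge stays inside one of these sets, and the level-$d$ edges form a perfect matching between them. By Lemma 1 we have a sale. Level $d$ has $n_d/(2t^j)$ edges and earns $1/(2t^j)$. So every stage earns $K/2$. ∎

**Lemma 9.** *If $\varphi$ is unsatisfiable, every sale has revenue at most $(4+6/\epsilon_0)K$.*

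*Proof.* Raising each price to the nearest red cost preserves the definition of a sale. So we may assume that all prices are among the $c_d$.

First consider the edges sold at a level deeper than their home. Those with home $d$ in stage $j$ form a forest on $n_d$ representatives, and each has price at most $c_d/(2t^{2j})$. In total they earn at most $\sum_jKt^j/(2t^{2j})\le K$. Delete them.

Now both endpoints of an edge deeper than $d$ have the same first $d$ step values. Hence every level-$d$ group has the form $P\times\{x\}$, with $P\subseteq V^j$. A full list $x$ of step values thus determines a partition $\Pi_d(x)$ for each step $d$, and each of these partitions refines the previous one.

Any single level earns at most $n_dc_d=1$. So the first steps of the stages earn at most $K$ together.

Let $d$ be any other step, in stage $j$. Every level-$d$ edge lies inside a level-$(d-1)$ group $P\times\{x'\}$, and its endpoints have the same type $\sigma$ at step $d$. Fix this group and $\sigma$. Let $m_0$ and $m_1$ be the numbers of level-$d$ groups inside it with step value $(\sigma,0)$ and $(\sigma,1)$, respectively. An edge between the two kinds has home $d$, and exists only if $P$ contains $\sigma$. By Lemma 1, the number of level-$d$ edges on these groups is at most $(m_0-1)+(m_1-1)$, plus one if $P$ contains $\sigma$.

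Sum over all groups and types, and multiply by $c_d$. For uniformly random $x$, level $d$ earns at most

$$\frac{\mathbb E\big[\,|\Pi_d(x)|-|\Pi_{d-1}(x)|\,\big]}{|V|^j}+\frac{\mathbb E\big[\sum_{P\in\Pi_{d-1}(x)}\operatorname{cov}(P)\big]}{2|V|^j}.$$

The first terms telescope to at most 1 in each stage. To bound the second terms, choose a uniformly random step $d_j$ in each stage $j$. Since stage $j$ has $Kt^j$ steps, they sum to at most

$$\frac K2\,\mathbb E\Big[\sum_{j=1}^K\tau_j\sum_{P\in\Pi_{d_j}(x)}\operatorname{cov}(P)\Big]\le K\Big(1+\frac2{1-\theta}\Big),$$

by Lemma 7. Adding the four contributions gives $K(4+2/(1-\theta))=(4+6/\epsilon_0)K$. ∎

**Theorem 2.** *There is an absolute constant $c>0$ such that, under ETH, for no $\delta>0$ can StackMST be approximated within $c/\delta$ in time $2^{O(n^\delta)}$.*

*Proof.* By Lemmas 8 and 9, the reduction has gap $K/(8+12/\epsilon_0)$. If $\varphi$ has $\nu$ variables, then $|V_0|=O(\nu^C)$ for an absolute constant $C$. Take $K=\lfloor1/(2C\delta)\rfloor$, so that $n^\delta=O(\sqrt\nu)$. An algorithm with ratio below the gap would decide 3SAT in time $2^{O(\sqrt\nu)}$. For sufficiently small $c$, the ratio $c/\delta$ is below the gap whenever $K\ge1$, and is below 1 when $K=0$. ∎

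## 4 The single-price algorithm is optimal on transversal matroids

In a transversal matroid, the elements are workers, and a set of workers is independent if they can be matched to distinct jobs for which they are qualified. The follower thus staffs all jobs at minimum total wage.

Our instances have jobs at many wage levels. A cheap blue worker is also qualified for a limited number of expensive jobs, determined by two labels that he carries. If all workers offered agree with one labeling, cheap workers can displace few expensive ones. If no good labeling exists, selling many cheap workers destroys the revenue from the expensive levels.

A *Label Cover* instance consists of a bipartite graph with edge set $E$, an alphabet $\Sigma$, and a set of satisfying pairs of symbols for every edge. A *labeling* assigns a symbol to each vertex.

**Theorem (Dinur and Steurer [11]).** *For every constant $c$, given a Label Cover instance of size $N$ with $|\Sigma|\le N$, it is NP-hard to distinguish whether some labeling satisfies all edges or every labeling satisfies at most a $(\log N)^{-c}$ fraction of them.*

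We use $c=6$, and call the two cases *satisfiable* and *unsatisfiable*. Fix an integer $g\ge2$ and put $U=2g|E|$. A *label* is a pair $z=(v,\alpha)$ of a vertex and a symbol. Its *share* is $w(z)=\deg(v)/U$. The labels of a labeling have total share $1/g$.

The next lemma is the standard list-decoding argument.

**Lemma 10.** *In the unsatisfiable case, let $Z$ be a set of labels with $w(Z)\le1$. Then at most a fraction $\xi=(2g+1)/\log^2N$ of the edges have a satisfying pair with both labels in $Z$.*

*Proof.* Let $\Lambda=\log^2N$. The vertices with more than $\Lambda$ labels in $Z$ have total degree at most $2g|E|/\Lambda$. Give every other vertex a random one of its labels in $Z$, if it has any. Each remaining edge under consideration is satisfied with probability at least $\Lambda^{-2}$. So there are at most $\Lambda^2\Lambda^{-3}|E|$ such edges. ∎

### 4.1 The construction

Given positive integers $a_1,\dots,a_k$, define

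$$A_j=a_1+\dots+a_j,\qquad c_j=1/A_j,\qquad n_j=Ua_j,\qquad H=\sum_{j=1}^k a_j/A_j.$$

We first describe the matroid as a network. Each element is a *supplier* of one unit. There are $k$ *pools*, and pool $j$ demands $n_j$ units. It is fed by:

- $n_j$ red suppliers of cost $c_j$;
- $n_j/|E|$ *edge gates* of capacity 1 for every edge of $E$;
- a *label gate* $(j,z)$ of integer capacity $w(z)n_j$ for every label $z$.

For each edge gate, belonging to an edge $uv$, and each satisfying pair $(\alpha,\alpha')$ of $uv$, create a blue supplier with *labels* $(u,\alpha)$ and $(v,\alpha')$. It may send its unit through that edge gate, or through a label gate $(i,z)$, where $i$ is any pool and $z$ is one of its two labels. A set of suppliers is independent if all their units can be routed without exceeding any capacity or demand.

To obtain a transversal matroid, replace pool $j$ by $n_j$ jobs, and each gate by as many jobs as its capacity. A red supplier is qualified for the jobs of its pool, and a blue supplier for the jobs of its gates. For every gate job, add a red element of cost 0 that is qualified for this job and for all jobs of the pool fed by the gate.

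A set of suppliers can be routed exactly when it can be matched together with all the zero-cost elements. So the network describes the contraction of the transversal matroid by those elements, and the two games have the same optimum. The transversal matroid has $n\le A_kN^{O(1)}$ elements.

**Lemma 11.** *In the satisfiable case, the leader can earn at least $(1-1/g)UH$.*

*Proof.* Fix a labeling that satisfies all edges. For each edge gate of pool $j$, price at $c_j$ the supplier that agrees with the labeling. Price all other blue suppliers above $c_1$.

By the greedy algorithm, the number of blue suppliers bought at price $c_j$ equals the increase in rank when they are added to all strictly cheaper suppliers. The cheaper suppliers reach pool $j$ only through the label gates of the labeling. So a maximum routing of them sends at most $n_j/g$ units to this pool. The new suppliers can fill the rest of the pool through their edge gates. The revenue is thus at least $(1-1/g)\sum_jc_jn_j=(1-1/g)UH$. ∎

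**Lemma 12.** *In the unsatisfiable case, every pricing earns at most $U(1+\xi H)$.*

*Proof.* Fix prices $p$, an optimal choice of the follower, and a routing for it. Below, $e$ and $f$ denote blue suppliers that he buys; we may assume there is one. Put $h(e)=c_j$ if $e$ feeds pool $j$. That pool has an unused red supplier, so $p(e)\le h(e)$. We also have the following exchange property.

> $(*)$ Suppose $f$ feeds pool $j$, $h(e)<p(f)$, and $z$ is a label of $e$. Then the gate $(j,z)$ is full, and $f$ does not use it.

Otherwise the follower could drop $f$, send $e$ through $(j,z)$, and buy a red supplier for the former pool of $e$. This would save $p(f)-h(e)>0$.

Let $p^*$ be the highest price of a bought blue supplier. For a label $z$, let $\ell(z)$ be the minimum of $h(e)$ over all $e$ having label $z$, or $\infty$ if there is none. Put $Z=\{z:\ell(z)<p^*\}$. By $(*)$, the label gates of $Z$ are all full in the pool fed by a supplier of price $p^*$. Hence $w(Z)\le1$. Also by $(*)$, a supplier using a gate $(j,z)$ has price at most $\ell(z)$. By the definition of $\ell$, such a supplier exists only if $\ell(z)\le c_j$.

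*Pools with $c_j<p^*$.* All labels of the blue suppliers feeding such a pool are in $Z$. By Lemma 10, at most $\xi n_j$ of them use edge gates, and these earn at most $\xi n_jc_j$. Those using label gates earn at most

$$n_j\sum_{z\in Z:\ \ell(z)\le c_j}w(z)\ell(z).$$

*Pools with $c_j\ge p^*$.* Let $y\le p^*$ be the highest blue price in the pool, or 0 if it has no blue supplier. By $(*)$, the gates $(j,z)$ with $\ell(z)<y$ are full, and each of their units earns at most $\ell(z)$. Every other unit of the pool earns at most $y$. Now $y\le\ell(z)$ for the other labels $z$ of $Z$, and $y\le p^*$. So the pool earns at most

$$n_j\Big(\sum_{z\in Z}w(z)\ell(z)+(1-w(Z))\,p^*\Big).$$

Let $m(y)=\sum_{j:\,c_j\ge y}n_j$. By the choice of the costs, $y\,m(y)\le U$ for every $y$. Summing over all pools, the revenue is at most

$$\xi UH+\sum_{z\in Z}w(z)\,\ell(z)\,m(\ell(z))+(1-w(Z))\,p^*m(p^*)\le\xi UH+U.\qquad∎$$

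### 4.2 The three bounds

**Theorem 3.** *For every $\epsilon>0$, the game on transversal matroids is NP-hard to approximate:*

1. *within $(1-\epsilon)\ln n$;*
2. *within $k-\epsilon$, when there are $k\ge2$ distinct positive red costs, for every fixed $k$;*
3. *within $(1-\epsilon)(1+\ln\rho)$, when the positive red costs are within a factor $\rho>1$ of each other, for every fixed $\rho$.*

*Proof.* In all three cases $A_k$ will be polynomial in $N$. Then $H\le1+\ln A_k=O(\log N)$, and $\xi H=o(1)$. By Lemmas 11 and 12, the gap is $(1-1/g-o(1))H$, where $g$ is an arbitrarily large constant.

For (1), take $a_j=1$ and $k=N^C$. Then $H\ge\ln k$ and $n\le kN^{O(1)}$, so $H\ge(1-O(1/C))\ln n$. Choose the constant $C$ large.

For (2), take $a_j=M^j$. Then $H\to k$ as the constant $M$ grows.

For (3), take $a_1=M$, followed by $\lfloor(\rho-1)M\rfloor$ terms equal to 1. The costs are within a factor $\rho$, and $H\to1+\ln\rho$ as $M$ grows. ∎

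The single-price algorithm matches all three bounds [8]. The reduction is polynomial, so under ETH the first bound also holds against time $2^{O(n^\delta)}$, for some $\delta=\delta(\epsilon)>0$. This is in sharp contrast with Theorem 1.

Joining a source to every supplier by a unit-capacity edge turns the follower's problem into minimum-cost flow. Hence the leading constant in the general single-follower guarantee of [2, 7] is optimal even for that network pricing game.

## 5 Open problems

Theorems 1 and 2 match for every constant $\delta$, but they do not determine the best ratio achievable in polynomial time. We list four questions.

1. Can the ratio $O(\log n/\log\log n)$ of Theorem 1 be achieved in polynomial time?
2. Does the trade-off $\Theta(1/\delta)$ persist when $\delta$ tends to zero with $n$? The instances of Section 3 grow too fast with $K$ to reach quasi-polynomial running times.
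3. Is there a reduction from StackMST$(\gamma,\Delta)$ to StackMST that preserves ratios up to a constant factor?
4. Do cographic, regular and binary matroids behave like graphs or like transversal matroids?
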